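\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}

\newcommand{\RR}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cSt}{{\mathcal S}_{neck}}
\newcommand{\cSu}{{\mathcal S}_{ulsc}}
\newcommand{\step}[1]{\vskip2mm\noindent\underline{#1}.\ }
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title[The lamination theorem in a $3$-manifold]
{Embedded minimal surfaces of fixed genus in an arbitrary $3$-manifold; The lamination theorem}
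\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the limits of embedded minimal surfaces of bounded genus in an arbitrary Riemannian $3$-manifold. No bound is assumed on area, index, curvature or injectivity radius.

The first main theorem says that a subsequence converges smoothly, with multiplicity one, away from a minimal lamination. This lamination has no singular points, its leaves are stable, and it contains every point where the curvature or the area blows up.

The second describes the leaves. Area blows up only along leaves of genus zero or one, a two-sided orientable leaf has at most two helicoidal points, and the genus bounds the number of neck points on any leaf with a helicoidal point.

As a consequence, the Choi--Schoen compactness theorem holds in every closed $3$-manifold of positive scalar curvature that has no stable minimal sphere or projective plane.
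\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

What can a sequence of embedded minimal surfaces of fixed genus in a fixed $3$-manifold converge to? This is the question behind the series \cite{CM1}--\cite{CM5} of Colding and Minicozzi. The compactness theorems in that series concern surfaces in balls of $\RR^3$ whose radii go to infinity, so they describe the sequence after a blow up. At the scale of the manifold itself their conclusions fail: the limit need not be a lamination, and the curvature can blow up on a wild set. In this paper we prove the compactness theorem that holds at that scale.

Throughout, $N$ is a smooth Riemannian $3$-manifold without boundary, not necessarily complete or orientable. The $\Sigma_i\subset N$ are properly embedded minimal surfaces without boundary, not necessarily connected. The {\it genus} of a surface is the largest number of disjoint simple closed curves that can be deleted without disconnecting any component; for orientable surfaces this is the usual genus. We make one assumption:
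\begin{equation}\label{e:genus}
\sup_i\ \genus(\Sigma_i\cap O)<\infty\quad\text{for each open $O\subset N$ with compact closure.}
\end{equation}
A minimal surface is called {\it stable} if it is two-sided and stable, or if it is one-sided and its two-sided double cover is stable.

The sequence can degenerate at a point $p$ in several ways:
\begin{itemize}
\item $p\in\cA$ if $\Area(B_r(p)\cap\Sigma_i)\to\infty$ for all $r>0$.
\item $p\in\cS$ if $\sup_{B_r(p)\cap\Sigma_i}|A|\to\infty$ for all $r>0$.
\item $p\in\cSt$ if, for each small $r>0$ and all large $i$, some component of $B_r(p)\cap\Sigma_i$ is not a disk. We have $\cSt\subset\cS$.
\item $p\in\cSu$ if $p\in\cS\setminus\cSt$.
\end{itemize}
The notation follows \cite{CM5}. Shrinking catenoids give a point of $\cSt$, and shrinking helicoids give a line of points of $\cSu$.

\begin{Thm}\label{t:lam}
Suppose that \eqref{e:genus} holds. There are a subsequence, a minimal lamination $\cL$ of $N$, and a minimal surface $\Sigma_\infty$ properly embedded in $N\setminus\cL$ (either may be empty) with the following properties:
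\begin{enumerate}
\item[(A)] The $\Sigma_i$ converge as sets to $\cL\cup\Sigma_\infty$. The convergence is smooth with multiplicity one near every point of $N\setminus\cL$, and near no point of $\cL$. In particular, $\cS\cup\cA\subset\cL$.
\item[(B)] Every leaf of $\cL$ is stable. On each compact set, the curvature of the leaves is bounded by a constant that depends only on $N$.
\end{enumerate}
\end{Thm}

The point is that $\cL$ is a lamination of \underline{all} of $N$: its leaves pass smoothly through the singular set. The next theorem gives the counterparts of the theorems of \cite{CM5} on two axes and on no mixing. Both now hold leaf by leaf.

\begin{Thm}\label{t:leaves}
The subsequence in Theorem \ref{t:lam} can be chosen so that:
\begin{enumerate}
\item[(C)] $\cA$ is a union of leaves of $\cL$ and contains $\cSu$.
\item[(D)] If $\Omega$ is a connected, two-sided, orientable open subset of a leaf in $\cA$, then
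\begin{equation}
2\,\genus(\Omega)+\#(\Omega\cap\cSu)\le 2 .
\end{equation}
\item[(E)] If each $\Sigma_i$ has genus at most $g$, then a leaf that meets $\cSu$ contains at most $g$ points of $\cSt$. For planar domains, no leaf meets both sets.
\end{enumerate}
\end{Thm}

Three examples explain the form of these statements.
\begin{enumerate}
\item In \cite{CM7}, disks in the unit ball converge to a flat disk $\cL$ together with two surfaces that spiral into it. Thus $\cL\cup\Sigma_\infty$ need not be a lamination. Colding and De Lellis \cite{CD} found similar spirals, around stable spheres, in closed manifolds of positive scalar curvature.
\item By \cite{CM6}, every $3$-manifold has metrics in which embedded minimal tori have no area bound. So $\cA$ can be nonempty for closed surfaces of fixed genus.
\item Take finitely many points at distinct heights in the unit ball of $\RR^3$. Small enough vertical catenoids centered at these points are disjoint in the ball. It follows that any closed subset of the ball is $\cSt$ for some sequence of genus zero. In particular, $\cS$ can be dense in a leaf.
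\end{enumerate}

For closed manifolds we get a priori estimates away from the stable surfaces.

\begin{Cor}\label{c:est}
Let $N$ be closed, and let $K\subset N$ be a compact set that meets no minimal lamination of $N$ with stable leaves. For each $g$, the closed embedded minimal surfaces in $N$ of genus at most $g$ have uniformly bounded area and curvature in $K$.
\end{Cor}

\begin{Cor}\label{c:psc}
If $N$ is closed and has positive scalar curvature, then every leaf of $\cL$ is a stable sphere or projective plane. If $N$ contains no such surface, then the closed embedded minimal surfaces of genus at most $g$ form a compact space in the smooth topology. In particular, their Morse indices are bounded.
\end{Cor}

Earlier compactness theorems in general $3$-manifolds have an additional hypothesis. Choi and Schoen \cite{CS} assume positive Ricci curvature, Anderson \cite{An} and White \cite{W3} assume an area bound, and Chodosh, Ketover and Maximo \cite{CKM} assume an index bound. For sequences of \underline{disks}, the limits are described in \cite{CM4}, \cite{MR}, \cite{W1} and \cite{HW}. Bernstein and Tinaglia \cite{BT} restricted the topology of the limit leaves in that case, a forerunner of (D). Meeks, P\'erez and Ros \cite{MPR2} treat singular laminations of $\RR^3$ with countable singular set. The last part of \cite{CM5} sketches the local structure of a sequence of bounded genus at an individual singular point. See \cite{MP} and \cite{P} for surveys.

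We use properness throughout. Meeks, P\'erez and Ros have conjectured a similar structure for the closure of a single complete, possibly non-proper, embedded minimal surface of finite genus in a $3$-manifold; see \cite{MP}. That conjecture is not settled here.

\subsection{Outline of the paper and of the proofs}

Part \ref{p:recall} lists the results that we quote.

In Part \ref{p:necks} we study $\cSt$. As in \cite{CM5}, each short curve gives a stable barrier, and the barriers converge to a disk of a definite size. The main new tool is Proposition \ref{p:three}, which says that among three necks, one always blocks the way between the other two. The idea comes from the pair of pants decomposition of \cite{CM5}, but the proposition allows connecting paths of \underline{any} length. This freedom lets us show that every piece of $\Sigma_i$ near the disk extends over it as a single-valued graph with at most three small holes. We call these graphs {\it sheets}. The holes of different sheets may fill out the disk, so we never remove the singular set as a whole. We follow one or two sheets at a time.

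In Part \ref{p:leaves} we glue the disks into leaves. Counting the sheets between two given sheets shows that the holonomy of a leaf is abelian. This gives stability by an argument from \cite{CM5}. Stability and Proposition \ref{p:three} then show that the leaves are complete.

In Part \ref{p:proofs} we handle the points where genus concentrates and prove the theorems.

\part{Earlier results}\label{p:recall}

\section{Disks, stable surfaces and laminations}

All balls $B_r(x)$ will be so small that they have compact closure and that the squared distance from any of their points is strictly convex on them. We use the convex hull property freely. In particular, a closed curve that is non-contractible in $\Sigma_i\cap B_r(x)$ is non-contractible in the intersection of $\Sigma_i$ with any larger such ball.

Two surfaces {\it cross} if they meet transversely at some point. Two minimal surfaces that share an interior point and do not cross agree near that point.

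\subsection{Results for disks}

The next two theorems are due to Colding and Minicozzi. The first is corollary $0.4$ of \cite{CM4}. The second comes from \cite{CM2} and \cite{CM4} and is recorded in this form in Part II of \cite{CM5}. Both are local. For their Riemannian versions, see \cite{MR}, \cite{W1} and \cite{HW}.

\begin{Thm}\label{t:two}
Each point of $N$ has a neighborhood and constants $c>1$, $\epsilon>0$ and $C$ so that the following holds for balls $B_{cr}(x)$ in this neighborhood. Let $\Sigma^1$ and $\Sigma^2$ be disjoint embedded minimal surfaces in $B_{cr}(x)$, with boundaries in $\partial B_{cr}(x)$, that both meet $B_{\epsilon r}(x)$. If $\Sigma^1$ is a disk, then $|A|\le C/r$ on every component of $\Sigma^1\cap B_r(x)$ that meets $B_{\epsilon r}(x)$.
\end{Thm}

\begin{Thm}\label{t:spiral}
Suppose that the $\Sigma_i$ converge to a lamination $\cL'$ of $N\setminus\cS$, and that all components of $\Sigma_i$ in some ball about $p\in\cS$ are disks. Then there are smaller balls $U\subset V$ about $p$ so that each $q\in\cS\cap U$ lies on an embedded minimal disk $\Gamma_q$ with boundary in $\partial V$. In normal coordinates these disks are graphs over a common plane. Moreover, $\Gamma_q\cap\cS=\{q\}$, and $\Gamma_q\setminus\{q\}$ lies in a leaf of $\cL'$ and is a smooth limit of embedded $2$-valued graphs in $\Sigma_i$ that wind around $q$.
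\end{Thm}

\subsection{Stable surfaces and laminations}

\begin{enumerate}
\item[(F1)] (\cite{Sc}.) If the universal cover of a minimal surface is stable, then $|A|\le C/\min\{1,d\}$, where $d$ is the intrinsic distance to its metric boundary. Locally, $C$ depends only on $N$.
\item[(F2)] (Appendix B of \cite{CM4}.) Embedded minimal surfaces without boundary and with locally uniformly bounded curvature converge, after passing to a subsequence, to a minimal lamination. Likewise, the closure of a disjoint union of such surfaces is a minimal lamination.
\item[(F3)] (\cite{MPR1}.) A minimal lamination of $B_r(q)\setminus\{q\}$ with $|A|\le C/\dist(\cdot,q)$ extends to a minimal lamination of $B_r(q)$.
\item[(F4)] (\cite{FS} and Appendix B of \cite{CM5}.) A two-sided minimal surface with a positive Jacobi field is stable. Stability is not affected by deleting a discrete set. A compact domain is stable if it has a stable regular cover with abelian deck group.
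\item[(F5)] (\cite{W3}.) Properly embedded minimal surfaces with locally bounded area and genus converge, after passing to a subsequence, to a smooth embedded minimal surface with multiplicities. The convergence is smooth where the multiplicity is one.
\item[(F6)] (\cite{W2}.) A closed set $X$ is a {\it $(2,0)$-set} if, whenever a smooth function $f$ has a local maximum on $X$, the two smallest eigenvalues of its Hessian there have non-positive sum. Limits of properly embedded minimal surfaces are $(2,0)$-sets. A $(2,0)$-set that lies on one side of a connected minimal surface and touches it contains it.
\end{enumerate}

We also need (F1) in the presence of one puncture.

\begin{Lem}\label{l:punct}
For each ball $B_R(o)$ there is a constant $C$ with the following property. Let $\Gamma\subset B_R(o)$ be a minimal surface that is complete up to $\partial B_R(o)$. If the universal cover of $\Gamma\setminus\{q\}$ is stable for some point $q$, then $|A|\le C$ on $\Gamma\cap B_{R/2}(o)$.
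\end{Lem}

\begin{proof}
Otherwise the usual blow up gives a complete non-flat minimal surface in $\RR^3$ whose universal cover, after deleting at most one point of $\RR^3$, is stable. Such a surface is flat by the argument of Gulliver and Lawson \cite{GL}; see the end of Appendix B in \cite{CM5}, where only the stability of the universal cover is used.
\end{proof}

\part{The structure near a neck}\label{p:necks}

\section{The singular sets}\label{s:sing}

Fix a countable base of balls. Pass to a subsequence so that, in each of them,
\begin{itemize}
\item the area, the supremum of $|A|$, and the genus of $\Sigma_i$ converge in $[0,\infty]$;
\item it is eventually independent of $i$ whether $\Sigma_i$ meets the ball, and whether all components of the intersection are disks.
\end{itemize}
Then $\cA$, $\cS$ and $\cSt$ are closed, and passing to a further subsequence does not change them. Every point outside $\cSt$ lies in a ball in which all components of $\Sigma_i$ are disks for large $i$. By (F2) we may assume that the $\Sigma_i$ converge to a lamination $\cL'$ of $N\setminus\cS$.

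Let $\cG\subset\cSt$ be the set of points $p$ such that $\Sigma_i\cap B_r(p)$ has positive genus for each $r$ and all large $i$. Genus is superadditive over disjoint open sets, so $\cG$ is discrete and closed by \eqref{e:genus}. {\it Until Part \ref{p:proofs} we work in $N\setminus\cG$.}

Let $\cZ$ be the closed set of points that have no neighborhood in which $\Sigma_i$ is eventually empty, or is eventually a single smoothly converging graph. We will show that $\cZ$ is the lamination $\cL$. Clearly $\cS\cup\cA\subset\cZ$.

A {\it patch} is a sequence of disks in $\Sigma_i$ that converges smoothly to a minimal disk. If the limit is an open subset of a surface $\Gamma$, then we speak of a patch {\it over} $\Gamma$. Away from $\cS$ the $\Sigma_i$ are locally unions of disjoint graphs. Hence a point of $N\setminus\cS$ is in $\cZ$ exactly when two disjoint patches converge to a disk through it. This condition propagates along the leaves of $\cL'$. It is not changed by passing to a subsequence, since the areas converge. So $\cZ\setminus\cS$ is a union of leaves of $\cL'$, which we call {\it multiple}. {\it From now on we pass to subsequences without comment.}

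Write $\Sigma_i(x,r)$ for the component of $\Sigma_i\cap B_r(x)$ that contains $x$. Any sequence $x_i\in\Sigma_i$ converging to a point $x\notin\cG$ is of one of two types:
\begin{itemize}
\item {\it Disk type}: for some fixed $r>0$, each $\Sigma_i(x_i,r)$ is a disk.
\item {\it Neck type}: there are $r_i\to0$ and non-contractible simple closed curves in $\Sigma_i(x_i,r_i)$.
\end{itemize}
The sequence is {\it regular} if the curvature of $\Sigma_i(x_i,r)$ is uniformly bounded for some $r>0$. In that case the $x_i$ lie in a patch whose limit contains $x$.

\begin{Lem}\label{l:reg}
A sequence $x_i\to x$ of disk type is regular in each of these cases:
\begin{enumerate}
\item $x\in\cSt$.
\item There are minimal graphs $G_i$ converging smoothly to a disk through $x$, and each $G_i$ is either disjoint from $\Sigma_i$ or contained in it.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Theorem \ref{t:two} to the disk through $x_i$ in a small ball about $x$. In (1), the second surface is a component of $\Sigma_i$ in this ball that contains a non-contractible curve close to $x$. In (2), it is $G_i$, unless $x_i\in G_i$, in which case there is nothing to prove.
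\end{proof}

\section{Stable barriers}

Fix $o\in N\setminus\cG$. Choose a ball $B=B_R(o)$ in which the $\Sigma_i$ have genus zero and whose boundary is transverse to all of them. A non-contractible simple closed curve $\gamma\subset\Sigma_i\cap B$ divides its component into two {\it sides}. Neither side is a disk, so both reach $\partial B$.

Let $C$ be given by Lemma \ref{l:punct}. Choose concentric balls $U\subset V\subset B$ as follows. The radius of $V$ is much smaller than $R$ and $1/C$, and the radius of $U$ is much smaller than that of $V$. Then any family of non-crossing minimal disks with $|A|\le C$ that span $V$ and meet $U$ consists of nearly horizontal graphs over a common plane in normal coordinates.

The next proposition is a version of the barrier construction in Part IV of \cite{CM5}. We need the additional property (B3).

\begin{Pro}\label{p:barrier}
Let $\gamma_i\subset\Sigma_i\cap B$ be non-contractible simple closed curves converging to $q\in U$, and let $\Sigma_i^+$ be the closure of one side of $\gamma_i$. There are connected stable minimal surfaces $D_i\subset\overline B$, an embedded minimal disk $\Gamma_q\ni q$ with $\partial\Gamma_q\subset\partial V$ and $|A|\le C$, and radii $s_i\to0$ so that:
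\begin{enumerate}
\item[(B1)] $\gamma_i\subset\partial D_i\subset\partial\Sigma_i^+$. Either $D_i=\Sigma_i^+$, or the interior of $D_i$ is disjoint from $\Sigma_i$.
\item[(B2)] $D_i\cap V$ contains a graph $G_i$ that converges smoothly to $\Gamma_q$ away from $q$. The set $G_i\cup\overline{B_{s_i}(q)}$ separates $V$, and $G_i$ is joined to $\gamma_i$ in $D_i\cap B_{s_i}(q)$.
\item[(B3)] For finitely many sequences of curves whose chosen sides $\Sigma_i^+$ are pairwise disjoint, the surfaces $D_i$ are pairwise disjoint.
\end{enumerate}
\end{Pro}

\begin{proof}
\step{The Plateau problem} We omit the index $i$. Choose an arc in $\Sigma\cap\overline B$ with endpoints on $\partial B$ that crosses $\gamma$ once. Push it off into the two adjacent components of $B\setminus\Sigma$. The linking numbers of the two resulting arcs with $\gamma$ differ by one. Let $W$ be the component that does not contain the arc with odd linking number. Then $\gamma$ alone bounds no surface in $\overline W$.

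Among the sets $E\subset W$ of finite perimeter, minimize
\begin{equation}\label{e:plateau}
\Area(W\cap\partial^*E)+\int_{\partial W}|1_E-1_{\Sigma^+}| ,
\end{equation}
and take a minimizer of least volume. This is the problem of minimizing area in $\overline W$ among surfaces homologous to $\Sigma^+$ with the same boundary. Since $W$ is mean convex, the solution $T$ is a stable embedded minimal surface that is smooth up to $\gamma$ and meets $\partial B$ only in $\partial\Sigma^+$; see \cite{HS} and \cite{MY}.

If an interior point of $T$ lies on $\Sigma$, then $T$ contains a whole component of $(\Sigma\cap B)\setminus\gamma$ by the maximum principle. That component reaches $\partial B$, so its closure is $\Sigma^+$. Let $D$ be the component of $T$ that contains $\gamma$. We have proved (B1), and $D$ reaches $\partial B$ by the choice of $W$.

\step{Disjointness} Take two curves with disjoint chosen sides. By (B1), the two surfaces do not meet on $\Sigma$. If they lie in different components $W$, then we are done.

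Otherwise let $E$ and $E'$ be the two minimizers. Replacing them by $E\setminus E'$ and $E'\setminus E$ does not increase the sum of the two functionals \eqref{e:plateau}, because the chosen sides are disjoint. So these sets are minimizers too, and $E\cap E'$ is null by the choice of least volume. Hence $D$ and $D'$ do not cross. If they met, then they would coincide, and $\gamma$ would lie in $D'$. This contradicts (B1), so (B3) holds.

\step{The limit} By (F1) and (F2), the $D_i$ converge to a lamination of $B\setminus\{q\}$ with $|A|\le C'/\dist(\cdot,q)$ near $q$. Each leaf has stable universal cover. The point $q$ is in the closure of this lamination, since $D_i$ joins $\gamma_i$ to $\partial B$. By (F3) the lamination extends across $q$, and by Lemma \ref{l:punct} its leaves satisfy $|A|\le C$ in $B_{R/2}(o)$. Let $\Gamma_q$ be the component through $q$ of the intersection of its leaf with $V$.

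Let $D_i'$ be the component of $D_i\cap V$ that contains $\gamma_i$. Every other disk of the lamination in a slightly larger ball misses $q$. The parts of $D_i$ near such a disk are therefore graphs over all of it, and they do not contain $\gamma_i$. It follows that $D_i'$ converges to $\Gamma_q$. Outside a small neighborhood of $q$, it is a finite embedded cover of the corresponding part of $\Gamma_q$, hence a union of graphs. At least one of these graphs is joined to $\gamma_i$ inside that neighborhood. Letting the neighborhood shrink slowly gives (B2).
\end{proof}

For $q\in\cSt\cap U$ we call $\Gamma_q\cap U$ a {\it neck disk}. By (B1), no limit of a patch crosses $\Gamma_q$. By Lemma \ref{l:reg}, every sequence of disk type converging to a point of $\Gamma_q$ is regular and lies in a patch over $\Gamma_q$. In particular, a neck disk contains no point of $\cSu$.

\section{Three necks}

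\begin{Pro}\label{p:three}
There do not exist $\rho>0$, distinct points $q_1,q_2,q_3\in U$, and non-contractible simple closed curves $\gamma_i^j\subset\Sigma_i\cap U$ with $\gamma_i^j\to q_j$, such that for each permutation $(j,k,l)$ of $(1,2,3)$ the curves $\gamma_i^j$ and $\gamma_i^k$ are joined by a path in
\begin{equation}
(\Sigma_i\cap U)\setminus B_\rho(q_l).
\end{equation}
\end{Pro}

Note that nothing is assumed about the lengths of the paths.

\begin{proof}
Suppose that such curves exist. We may take $\rho$ much smaller than the distances between the $q_j$. No one of the curves separates the other two. For each curve, choose the side that contains neither of the others. These three sides are pairwise disjoint. Proposition \ref{p:barrier} gives pairwise disjoint surfaces $D_i^j$, containing graphs $G_i^j$ that converge to non-crossing disks.

Take a vertical segment in $V$, away from the balls $B_\rho(q_j)$, that crosses each of the three graphs once. Let $G_i^l$ be the graph that it crosses second. Then the other two crossing points lie in different components of
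\begin{equation}\label{e:cut}
V\setminus\big(G_i^l\cup\overline{B_{\rho/2}(q_l)}\big).
\end{equation}

On the other hand, we can join these two points as follows. Go along $G_i^j$, avoiding $B_\rho(q_l)$, until we are close to $q_j$, and then along $D_i^j$ to $\gamma_i^j$. Follow the given path to $\gamma_i^k$. Then go along $D_i^k$ and $G_i^k$ in the same way. The first and last parts miss $D_i^l$ by (B3). The middle part misses $D_i^l$ by (B1), since it lies outside the chosen side of $\gamma_i^l$. So the whole path lies in \eqref{e:cut}, which is a contradiction.
\end{proof}

\section{Sheets over a neck disk}

In this section $q\in\cSt\cap U$, and $\Gamma_q$, $G_i$ and $s_i$ are given by Proposition \ref{p:barrier}. We are free to increase the $s_i$, as long as they go to zero.

\subsection{Finding patches}

A priori, every point of $\Sigma_i$ near $\Gamma_q$ might be close to a small neck. The next lemma rules this out.

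\begin{Lem}\label{l:patch}
Let $B_r(q)\subset U$, and let $x_i\in\Sigma_i\setminus\overline{B_{s_i}(q)}$ converge to $q$. Then $x_i$ can be joined to a patch over $\Gamma_q$ by a path in $\Sigma_i\cap B_r(q)\setminus\overline{B_{s_i}(q)}$.
\end{Lem}

\begin{proof}
Choose distinct points $a_1,a_2,a_3\ne q$ in $\Gamma_q\cap B_r(q)$ and a small $\rho>0$. For a permutation $(j,k,l)$, set
\begin{equation}
O^j=B_r(q)\setminus\big(\overline{B_\rho(a_k)}\cup\overline{B_\rho(a_l)}\big).
\end{equation}
Let $X_i^j$ be the component of $\Sigma_i\cap O^j\setminus\overline{B_{s_i}(q)}$ that contains $x_i$, and let $X^j\subset O^j$ be the limit of these sets. By (B1) and (B2), $X^j$ lies in the closure of one side of $\Gamma_q$. It contains $q$.

\step{$X^j$ is a $(2,0)$-set} This is clear away from $q$. Suppose that $f|_{X^j}$ has a local maximum at $q$ and that the two smallest eigenvalues of its Hessian have positive sum. Set $d=\dist(\cdot,q)$. After subtracting $d^4$, we may assume that $f\le f(q)-4\eta$ on $X^j\cap\partial B_t(q)$ for some small $t,\eta>0$.

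On any minimal surface in $B_t(q)$ we have $\Delta\log d\ge-C'$. Hence, for small $\varepsilon>0$, the function $f+\varepsilon\log(d/t)$ is strictly subharmonic on $X_i^j\cap B_t(q)$. By the convex hull property $X_i^j$ reaches $\partial B_t(q)$, so it has a point at any prescribed small distance from $q$. Choose this distance first, and then $\varepsilon$, so that the function is at least $f(q)-2\eta$ at that point. For large $i$ the function is at most $f(q)-3\eta$ on the outer boundary, and it goes to $-\infty$ on the inner boundary. So it has an interior maximum, which is impossible.

\step{Completing the proof} By (F6), $X^j$ contains the connected surface $\Gamma_q\cap O^j$. Thus there are points $x_i^j\in X_i^j$ converging to $a_j$. If all three of these sequences were of neck type, then the paths through $x_i$ would contradict Proposition \ref{p:three}. So one of them is of disk type, and it lies in a patch over $\Gamma_q$.
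\end{proof}

\subsection{Extending patches}

Let $\Delta$ be a disk in a minimal surface. A {\it sheet} over $\Delta$ is a sequence of normal graphs in $\Sigma_i$, each defined over $\Delta$ minus at most three small disks, such that the small disks shrink to points and the graphs converge smoothly to $\Delta$ on compact sets away from those points. We call these points the {\it holes} of the sheet.

\begin{Pro}\label{p:sheet}
Every patch over the neck disk $\Gamma_q\cap U$ extends to a sheet over it.
\end{Pro}

\begin{proof}
\step{There are at most three holes} Try to continue the patch, through a chain of patches, along a path $c$ in $\Gamma_q\cap U\setminus\{q\}$. Suppose that this fails for some subsequence, and let $t$ be the infimum of the times at which some subsequence fails. Choose a subsequence that fails at times tending to $t$. Choose $t_i\uparrow t$ so slowly that the lifts of $c|_{[0,t_i]}$ exist and converge. Their endpoints converge to $c(t)$ and are not regular. So they are of neck type.

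Delete the point $c(t)$ and repeat. Suppose that we find three distinct points $a_1,a_2,a_3$ in this way. After a small perturbation, the path to $a_j$ avoids the other two points. The three lifted paths start in the same patch and end at small necks, which contradicts Proposition \ref{p:three}. Hence there is a set $F\ni q$ of at most three points so that the patch continues along every path in $\Gamma_q\cap U\setminus F$.

\step{The continuation closes up} It suffices to show that a small circle about any $a\in F$ lifts to a closed curve. Suppose not. Then three concentric small circles $c_1,c_2,c_3$ about $a$ all have lifts that are not closed. These lifts are disjoint from $G_i$.

Lift $c_j$ repeatedly, going in the direction in which the second turn is closer to $G_i$ than the first. Continue for as long as $\Sigma_i$ has slope less than one over $\Gamma_q$. By embeddedness, we obtain a spiral trapped between its first turn and $G_i$. The spiral is finite, since $\Sigma_i$ is properly embedded. So it ends at a point $x_i^j$ where the slope is one.

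The $x_i^j$ converge to a point $a_j\in c_j$. They are not regular, since a patch over $\Gamma_q$ has slope going to zero. So they are of neck type. Join the first turns of the three spirals by the lift of a radial segment that misses $a_1$, $a_2$ and $a_3$. The spiral over $c_j$ stays a definite distance from $a_k$ for $k\ne j$. This contradicts Proposition \ref{p:three}.
\end{proof}

\begin{Cor}\label{c:two}
There are two disjoint sheets over each neck disk, one in each side of $\gamma_i$. In particular, neck disks are contained in $\cZ$.
\end{Cor}

\begin{proof}
Each side of $\gamma_i$ has a point on $\partial B_{2s_i}(q)$ that is joined to $\gamma_i$ in that side within $\overline{B_{2s_i}(q)}$. Apply Lemma \ref{l:patch} and Proposition \ref{p:sheet} to these two points. The resulting paths and sheets avoid $\gamma_i$, so they stay in their own sides.
\end{proof}

So far $\Gamma_q$ depends on a subsequence. To remove this dependence, cover $N\setminus\cG$ by countably many balls $U$. Choose a diagonal subsequence along which $G_i$ converges for each point in a countable dense subset of $\cSt\cap U$, for each $U$.

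Now take any $q\in\cSt\cap U$ and a neck disk at $q$ obtained from any further subsequence. It is a limit of sheets, so it crosses none of the countably many disks. It therefore does not cross a limit of those disks passing through $q$, and so it agrees with that limit. Thus the neck disk at $q$ is independent of all choices.

\part{The leaves}\label{p:leaves}

The set $\cZ\setminus\cG$ is the union of three kinds of minimal surfaces: the multiple leaves of $\cL'$, the disks $\Gamma_q$ of Theorem \ref{t:spiral}, and the neck disks. Away from finitely many points, each of these is a smooth limit of parts of the $\Sigma_i$. So no two of them cross, and any two agree near each common point.

Gluing them together writes $\cZ\setminus\cG$ as a disjoint union of connected, injectively immersed minimal surfaces. We call these the {\it leaves}. The set $\cSu$ is discrete and closed in each leaf, by Theorem \ref{t:spiral} and because neck disks miss it. We do not yet know that the leaves are complete.

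\section{Each leaf is stable}

Let $\Gamma$ be a leaf and $K\subset\Gamma\setminus\cSu$ a compact connected domain. If $K$ is one-sided, replace it by its two-sided double cover, and pull back the $\Sigma_i$ to the corresponding cover of a tubular neighborhood.

Cover $K$ by finitely many small convex disks $\Delta_\alpha\subset\Gamma$, each with closure either disjoint from $\cS$ or contained in a neck disk. Every patch over $\Delta_\alpha$ extends to a sheet over $\Delta_\alpha$. In the first case this follows from the curvature bound, and in the second from Proposition \ref{p:sheet}.

By embeddedness, two sheets over $\Delta_\alpha$ either agree, in which case we identify them, or one lies strictly above the other. A sheet over $\Delta_\alpha$ continues uniquely to any overlapping $\Delta_\beta$, and the order is preserved. Hence a sheet $P$ can be continued along any path $c$ in $K$. The result $cP$ depends only on the homotopy class of $c$. Only countably many sheets will be involved, so one diagonal subsequence serves for all of them.

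\begin{Lem}\label{l:hol}
For each loop $c$ in $K$ there are integers $\tau_i(c)$ with these properties for large $i$:
\begin{enumerate}
\item $\tau_i(cc')=\tau_i(c)+\tau_i(c')$.
\item For any sheet $P$, we have $cP=P$ if and only if $\tau_i(c)=0$.
\end{enumerate}
In particular, commutators act trivially on sheets.
\end{Lem}

\begin{proof}
Fix $\delta>0$ much smaller than the disks $\Delta_\alpha$ and their overlaps. Let $P\le Q$ be sheets over $\Delta_\alpha$. Consider all graphs in $\Sigma_i$, with gradient at most one, that are defined over $\Delta_\alpha$ minus three disks of radius $\delta$ and lie weakly between $P$ and $Q$.

Any sequence of such graphs contains a patch over $\Delta_\alpha$, and so extends to a sheet. Arguing by contradiction, we see that for large $i$ \underline{all} of these graphs extend over $\Delta_\alpha$ minus three much smaller disks. Identify two of them if their extensions overlap. The classes are linearly ordered by height. There are finitely many, since each has a definite area. Let $n_i(P,Q)+1$ be their number, and set $n_i(Q,P)=-n_i(P,Q)$. Then $n_i$ is additive, and $n_i(P,Q)=0$ exactly when $P=Q$.

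The same argument by contradiction shows that, for large $i$, continuation to an overlapping disk $\Delta_\beta$ is a bijection between the classes over $\Delta_\alpha$ and those over $\Delta_\beta$. Therefore
\begin{equation}
n_i(cP,cQ)=n_i(P,Q).
\end{equation}
It follows that $\tau_i(c)=n_i(P,cP)$ does not depend on $P$. This gives (1) and (2).
\end{proof}

\begin{Pro}\label{p:stable}
Every leaf is stable.
\end{Pro}

\begin{proof}
By Corollary \ref{c:two} and the definition of a multiple leaf, there are two sheets $P<Q$ over one of the $\Delta_\alpha$. By Lemma \ref{l:hol}, both continue to single-valued graphs over larger and larger compact subsets of $\hat K\setminus\hat F$. Here $\hat K$ is the maximal abelian cover of $K$, and $\hat F$ is the discrete set of holes.

The difference of the two graphs is positive. It satisfies a linear elliptic equation whose coefficients converge to those of the Jacobi equation. Normalize it to be one at a fixed point. By the Harnack inequality, it converges to a positive Jacobi field on $\hat K\setminus\hat F$. By (F4), $\hat K$ is stable, and then so is $K$. Since $K$ was arbitrary and $\cSu$ is discrete in $\Gamma$, the leaf is stable by (F4).
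\end{proof}

\section{Each leaf is complete}

Call $q\in N\setminus\cG$ an {\it endpoint} of a leaf $\Gamma$ if it is the limit of a path of finite length in $\Gamma$ that leaves every compact subset of $\Gamma$. An endpoint lies in $\cS$, since $\cL'$ is a lamination of $N\setminus\cS$.

\begin{Pro}\label{p:complete}
No leaf has an endpoint in $N\setminus\cG$.
\end{Pro}

\begin{proof}
Suppose that a path $c\subset\Gamma$ has the endpoint $q$. Let $U$ be the ball about $q$ from Theorem \ref{t:spiral} if $q\in\cSu$, and from Part \ref{p:necks} if $q\in\cSt$. Let $\Gamma_0$ be the component of $\Gamma\cap U$ that contains the tail of $c$.

Consider the disks $\Gamma_a$, where $a\in\cS\cap U$ in the first case and $a\in\cSt\cap U$ in the second. They span $U$. If $\Gamma_0$ met one of them, then it would be contained in it, and $c$ would converge inside $\Gamma$. So
\begin{equation}\label{e:miss}
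\Gamma_0\text{ is disjoint from all of these disks.}
\end{equation}

\step{It suffices to show that $\Gamma_0$ has at most two endpoints in $U$} Assume this. By Proposition \ref{p:stable} and (F1), $|A|\le C/\dist(\cdot,q)$ on $\Gamma_0$ near $q$. By (F2) and (F3), the closure of $\Gamma_0$ is a lamination of a small ball about $q$. The path $c$ has finite length, so its tail lies in the leaf of this lamination that passes through $q$. That leaf does not cross $\Gamma_q$, so it agrees with $\Gamma_q$ near $q$. This contradicts \eqref{e:miss}.

\step{The case $q\in\cSu$} Distinct singular points in $U$ lie on disjoint disks. Of any three of these disks, one separates the other two. By \eqref{e:miss}, the closure of $\Gamma_0$ meets at most two of them. So $\Gamma_0$ has at most two endpoints in $U$. We conclude that no leaf has an endpoint in $\cSu$.

\step{The case $q\in\cSt$} By the previous case, all endpoints of $\Gamma_0$ in $U$ lie in $\cSt$. Suppose that $a_1,a_2,a_3$ are three of them. Join a base point to $a_j$ by a path $c_j$ in $\Gamma_0\setminus\cSu$. By \eqref{e:miss}, $c_j$ avoids $\cS$ and stays a definite distance from $a_k$ for $k\ne j$.

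Fix a patch at the base point and lift longer and longer parts of $c_j$. We get points $x_i^j\to a_j$ in $\Sigma_i$. If this sequence were of disk type, then it would be regular by Lemma \ref{l:reg}, and it would lie in a patch over $\Gamma_{a_j}$. The tail of $c_j$ would then lie in $\Gamma_{a_j}$, contrary to \eqref{e:miss}. So all three sequences are of neck type. This contradicts Proposition \ref{p:three}.
\end{proof}

\part{Completing the proofs}\label{p:proofs}

\section{The proof of Theorem \ref{t:lam}}

By Propositions \ref{p:stable} and \ref{p:complete} and by (F1), the leaves have locally bounded curvature in $N\setminus\cG$. They are disjoint and their union is closed there. So $\cZ\setminus\cG$ is a minimal lamination of $N\setminus\cG$ by (F2).

Near a point $p\in\cG$, (F1) gives $|A|\le C/\dist(\cdot,p)$. By (F3), the closure $\cL$ of $\cZ\setminus\cG$ is a minimal lamination of $N$. Its leaves are stable by (F4), and (F1) now gives the curvature bound in (B).

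We claim that $\cG\subset\cL$. If $p\in\cG\setminus\cL$, then the $\Sigma_i$ converge smoothly with multiplicity one in a punctured ball about $p$. They meet a generic small sphere about $p$ in curves of bounded length. By the first variation formula, they have bounded area inside it. By (F5), the convergence is smooth at $p$ as well, which contradicts $p\in\cS$.

Thus $\cL=\cZ$. Let $\Sigma_\infty$ be the union of the leaves of $\cL'$ that are not multiple. Then (A) follows from the definition of $\cZ$. \qed

\begin{proof}
(of Corollaries \ref{c:est} and \ref{c:psc}.) If Corollary \ref{c:est} failed, then Theorem \ref{t:lam} would give a point of $\cS\cup\cA\subset\cL$ in $K$.

In a closed $3$-manifold of positive scalar curvature, every complete stable minimal surface is a sphere or a projective plane; see \cite{FS} and \cite{SY}. If there are none, then $\cL$ is empty. So every sequence has a subsequence that converges smoothly with multiplicity one.
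\end{proof}

\section{The proof of Theorem \ref{t:leaves}}

\subsection{Property (C): Area blows up along leaves}

Say that a leaf has {\it infinite multiplicity} if, for every $m$, some subsequence has $m$ distinct sheets over a disk in it. Sheets continue along the leaf and $\cA$ is closed, so such a leaf is contained in $\cA$.

Suppose that a leaf contains $p\in\cSu$. By Theorem \ref{t:spiral}, some sheet does not close up around $p$. By Lemma \ref{l:hol}, its successive turns are all distinct, so the leaf has infinite multiplicity. This proves that $\cSu\subset\cA$.

We show next that the leaf through any $p\in\cA\setminus\cG$ has infinite multiplicity. This is clear if $p\notin\cS$, and we have just seen it for $p\in\cSu$. So let $p\in\cSt$, and suppose that the largest possible number of distinct sheets over its neck disk is $m<\infty$.

Fix $m$ such sheets. Choose $r$ so that they have no hole in $\overline{B_r(p)}$ other than $p$. Increase $s_i$ so that their boundaries in $B_r(p)$ lie in $B_{s_i}(p)$. Suppose that there were points $x_i\to p$ in $\Sigma_i$ lying neither on these sheets nor in $\overline{B_{s_i}(p)}$. The path in Lemma \ref{l:patch} could not meet the $m$ sheets. It would therefore lead to one more sheet, which is impossible. So $\Sigma_i$ meets each sufficiently small fixed sphere about $p$ only in the $m$ sheets. The first variation formula then bounds the area near $p$, contrary to $p\in\cA$.

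Finally, the first variation formula also shows that no point of $\cG$ is isolated in $\cA$. So $\cA$ is the closure of a union of leaves of $\cZ\setminus\cG$, and hence a union of leaves of $\cL$.

\subsection{Property (D): The topology of the leaves in $\cA$}

Let $K\subset\Omega\setminus(\cSu\cup\cG)$ be a compact connected domain of genus $h$ with $b$ boundary curves. Suppose that $b_1$ of these curves act nontrivially on sheets. A small circle about a point of $\cSu$ acts nontrivially. So it suffices to prove that
\begin{equation}\label{e:count}
2h+b_1\le2 .
\end{equation}

By Lemma \ref{l:hol}, $\pi_1(K)$ acts on sheets through a finitely generated torsion-free abelian group $\ZZ^k$, and this group acts freely.

If $k=0$, then $b_1=0$, and every sheet extends to a graph over $K$ minus finitely many small disks. There are arbitrarily many disjoint such graphs. So $h=0$ by \eqref{e:genus}.

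If $k\ge1$, let $\tilde K\to K$ be the corresponding regular cover. Continuing one sheet embeds any compact part of $\tilde K$, minus finitely many small disks, in $\Sigma_i$ for large $i$. By \eqref{e:genus}, $\tilde K$ has finite genus.

Let $K_n\subset\tilde K$ be the union of the fundamental domains indexed by a cube of side $n$ in $\ZZ^k$. Up to errors of order $n^{k-1}$, it has no components, its Euler characteristic is $n^k(2-2h-b)$, and it has $n^k(b-b_1)$ boundary curves. For the last count, note that a boundary curve of $K_n$ is either a closed lift of a boundary curve of $K$ or meets the frontier of $K_n$ in $\tilde K$. Hence
\begin{equation}
2\,\genus(K_n)=n^k\,(2h+b_1-2)+O(n^{k-1}).
\end{equation}
The left side is bounded, so \eqref{e:count} follows.

\subsection{Property (E): No mixing on a leaf}

Let $\Gamma$ be a leaf of $\cL$ that contains $q\in\cSu$ and distinct points $p_1,\dots,p_m\in\cSt\setminus\cG$. Let $\gamma_i^j\to p_j$ be non-contractible simple closed curves in $\Sigma_i$. Fix a small ball $B_r(q)$, disjoint from $\cSt$, in which all components of $\Sigma_i$ are disks. The curvature blows up at $q$. So by Theorem \ref{t:two}, only one of these components, say $Y_i$, meets a fixed smaller ball about $q$.

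As in Corollary \ref{c:two}, each of the two sides of $\gamma_i^j$ leads, inside a small ball about $p_j$, to a patch over $\Gamma$. Continue this patch along a path in $\Gamma$ that ends close to $q$. We can choose the path to avoid $\cG$, $\cSu$, the points $p_1,\dots,p_m$, and the finitely many holes of the sheet along the way. The continuation ends in $Y_i$.

Thus both sides of every $\gamma_i^j$ are joined to $Y_i$ in the complement of all $m$ curves. So deleting these curves disconnects no component of $\Sigma_i$.

In addition, a small ball about each point of $\cG$ contains a curve of $\Sigma_i$ that does not separate its component in that ball. We can take these balls disjoint from $B_r(q)$ and from the curves and paths above. It follows that
\begin{equation}
m+\#\cG\le\genus(\Sigma_i)\le g .
\end{equation}
This proves (E) and completes the proof of Theorem \ref{t:leaves}. \qed

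\end{document}
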